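\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\U{{\cal U}}
\def\Mat{{\rm Mat}}
\def\err{{\rm err}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\rms}{rms}

\newenvironment{stat}[1]{\par\medskip\noindent{\bf #1.}\ \it}{\par\medskip}
\newenvironment{pf}[1][Proof]{\par\noindent{\it #1.}\ }
 {\mbox{\ }\hfill\rule{2mm}{2mm}\par\medskip}

\title{\bf On the Bernoulli property of quantized Arnold cat maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that an automorphism of a simple non-commutative torus induced by an
integer matrix is an entropic K-system if and only if it is conjugate, in the
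tracial representation, to a Connes--St{\o}rmer Bernoulli shift. This applies
to the quantized cat maps of Narnhofer and Neshveyev. The result is deduced
from a necessary and sufficient condition, stated in terms of completely
positive maps, for an automorphism of a finite von Neumann algebra to be
Bernoulli. We also give a K-automorphism of the hyperfinite II$_1$-factor
which is not Bernoulli.
\end{abstract}

\bigskip

\section{Introduction}
Ergodic automorphisms of tori are K-systems by a theorem of Rohlin, and
Katznelson \cite{Kat} showed that they are in fact Bernoulli. His result rests
on Ornstein's theory \cite{O}, which has two halves: the isomorphism theorem
for shifts, and criteria for recognizing a shift. For non-commutative tori the
analogue of the first statement is known. Narnhofer \cite{Nar} and Neshveyev
\cite{N} proved that for special values of the deformation parameter the cat
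map is an entropic K-system in the sense of \cite{NT1}; for almost all values
its entropy vanishes \cite{NT2}. Recently Nicoara and Popa \cite{NP} obtained
the first half of a non-commutative Ornstein theory: the Bernoulli shifts of
Connes and St{\o}rmer \cite{CS} are classified by entropy. Their proof is a
coding between the canonical Cartan subalgebras. A quantized cat map comes with
no evident invariant abelian subalgebra, and it is singled out in \cite{N} as
the one class of K-systems not obtained from the sufficient condition of
Golodets and Neshveyev \cite{GN}.

Here we supply a recognition criterion (Theorem 2) and deduce the quantum
version of Katznelson's theorem in every dimension (Theorem 1). The criterion
is modelled on Shields' almost block independence \cite{Sh}. Its proof uses a
version of Haagerup's theorem on $\delta$-related tuples \cite{H} which is
uniform in the number of operators, and a substitute for the markers of
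classical coding theory, which we extract from Gaussian fluctuations. To verify
the criterion for cat maps we apply the completely positive maps of Voiculescu
\cite{V} and Neshveyev \cite{N} to long blocks.

\bigskip

\section{The Bernoulli property of quantized cat maps}
Every von Neumann algebra below carries a fixed faithful normal tracial state
$\tau$. A {\it system} $(M,\alpha)$ is such an algebra, with separable predual,
together with a $\tau$-preserving automorphism. Entropy is that of \cite{CS}.
Let $p=(p_1,\ldots,p_r)$, $r\ge2$, be a positive probability vector. In the
product $\bigotimes_\Z(\Mat_r,{\rm Tr}(\diag(p)\,\cdot))$ take the matrix units
$e_{vv'}$, where $v,v'$ are words of equal probability on the same finite
interval. They generate a copy of the hyperfinite II$_1$-factor $R$. The shift
on it is the Connes--St{\o}rmer shift, of entropy $-\sum p_i\log p_i$. A system
is {\it Bernoulli} if it is conjugate to one of these shifts or to the shift on
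$R^{\otimes\Z}$, which has infinite entropy.

Let $\omega$ be a bicharacter on $\Z^d$, and $M_\omega$ the algebra generated
by unitaries $u_g$, $g\in\Z^d$, with $u_gu_h=\omega(g,h)u_{g+h}$ and
$\tau(u_g)=0$ for $g\ne0$. We assume that
$\kappa(g,h)=\omega(g,h)\bar\omega(h,g)$ is non-degenerate. This means that the
non-commutative torus is simple, and it gives $M_\omega\cong R$.

\begin{stat}{Theorem 1}
Let $T\in{\rm GL}_d(\Z)$, and let $\alpha$ be an automorphism of $M_\omega$
with $\alpha(u_g)\in\T u_{Tg}$ for all $g$. The following are equivalent:

{\rm(i)} $(M_\omega,\alpha)$ is Bernoulli;

{\rm(ii)} $(M_\omega,\alpha)$ is an entropic K-system;

{\rm(iii)} $\kappa(g,T^nh)\to1$ as $n\to\infty$, for all $g,h\in\Z^d$.

\noindent
In this case $T$ is hyperbolic and the entropy is
$\frac12\sum_{|\lambda_i|>1}\log|\lambda_i|$, where the $\lambda_i$ are the
eigenvalues of $T$ counted with multiplicity.
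\end{stat}

For the rotation algebra, $d=2$ and $\kappa(g,h)=e^{2\pi i\theta\det(g,h)}$.
Let $T\in{\rm SL}_2(\Z)$ have an eigenvalue $\lambda$ with $|\lambda|>1$. Since
$(\lambda-T)T^n\to0$, condition (iii) holds for every
$\theta\in(\Z+\Z\lambda)\setminus\Z$. This includes all the non-zero parameters
of \cite[Theorem 1]{N}. So these cat maps are Bernoulli shifts of entropy
$\frac12\log|\lambda|$. In particular they have invariant Cartan subalgebras
and do satisfy the condition of \cite{GN}. By \cite{NP}, or by Section 3, two of
them are conjugate if and only if they have the same $|{\rm Tr}\,T|$, whatever
their parameters $\theta$ in this set.

\medskip
To state the general result we need some notation. A {\it Markov map} is a
unital, completely positive, trace-preserving map $\Phi\colon M\to N$. It is a
contraction for $\|\cdot\|_2$, and its adjoint $\Phi^*$ is a Markov map. Put
$$
d_\Phi(x,y)^2=\|x\|_2^2+\|y\|_2^2-2\,{\rm Re}\,\tau(y^*\Phi(x)),\qquad
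\Delta_\Phi(x)^2=\|x\|_2^2-\|\Phi(x)\|_2^2 .
$$
If $\xi$ is the cyclic vector of the $M$-$N$-bimodule defined by $\Phi$, then
$d_\Phi(x,y)=\|x\xi-\xi y\|$. Both $d_\Phi$ and $\Delta_\Phi$ are seminorms, and
\begin{gather}
d_\Phi(x,y)^2=d_\Phi(x^*,y^*)^2=d_{\Phi^*}(y,x)^2
 =\Delta_\Phi(x)^2+\|\Phi(x)-y\|_2^2,\label{d1}\\
d_{\Psi\Phi}(x,z)\le d_\Phi(x,y)+d_\Psi(y,z),\label{d2}\\
d_\Phi(xx',yy')\le\|x\|\,d_\Phi(x',y')+\|y'\|\,d_\Phi(x,y).\label{d3}
\end{gather}
To see (\ref{d2}), glue the two Hilbert spaces along their common subspace
$L^2(N)$. For self-adjoint $x,y$ we also have
$d_\Phi(e^{ix},e^{iy})\le d_\Phi(x,y)$. We call $\Phi$ {\it $\delta$-isometric}
if $\Delta_\Phi(x)\le\delta$ whenever $\|x\|\le1$. We write $\rms_ic_i$ for the
root mean square of a finite family of numbers, and $\U$ for a free ultrafilter.
All ultraproducts are tracial.

A {\it model of length $n$} for $(M,\alpha)$ consists of a full matrix algebra
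$F$ and a Markov map $\Psi\colon F^{\otimes\Z}\to M$ such that
$\Psi S=\alpha^n\Psi$, where $S$ is the shift. Its {\it rate} is
$\frac1n\log\rank F$, where $\rank\Mat_D=D$. Let $\psi\colon F\to M$ be the
restriction of $\Psi$ to the zeroth factor. For $x\in M$ and $j\in\Z$, let
$x[j]$ be the conditional expectation of $\Psi^*(\alpha^jx)$ onto the factor with
index $\lfloor j/n\rfloor$. Then $x[j+n]=S(x[j])$, and we set
$$
\err_\Psi(x)=\rms_{0\le j<n}d_\Psi(x[j],\alpha^jx)
 =\rms_{0\le j<n}\Delta_{\psi^*}(\alpha^jx).
$$
This is a seminorm dominated by $\|\cdot\|_2$.

\begin{stat}{Theorem 2}
A system $(M,\alpha)$ with $M\ne\C1$ is Bernoulli if and only if it has models
$(F_k,\Psi_k)$ of lengths $n_k\to\infty$ such that

{\rm(A)} $\err_{\Psi_k}(x)\to0$ for every $x\in M$;

{\rm(B)} $\psi_k$ is $\delta_k$-isometric, with $\delta_k\to0$.

\noindent
The rates of any such sequence converge to the entropy of $\alpha$.
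\end{stat}

Theorem 2 is proved in the next section. We first derive Theorem 1 from it.

\medskip
\begin{pf}[Proof of Theorem 1]
Bernoulli shifts satisfy the condition of \cite{GN}, recalled in Section 4, with
$M_0$ the algebra of the negative half-line. So (i) implies (ii). Entropic
K-systems of type II$_1$ are strongly asymptotically abelian \cite{BN}, and
$\|[u_g,\alpha^n(u_h)]\|_2=|1-\kappa(g,T^nh)|$. So (ii) implies (iii). Assume
(iii). We shall construct models, writing $e(t)=e^{2\pi it}$.

\smallskip
{\it Step 1: an invariant integral form.}
Fix $g$ and write $\kappa(g,T^n\cdot)=e(\ell_n(\cdot))$ with real linear
functionals $\ell_n\to0$. The functional $\ell_nT-\ell_{n+1}$ is integral, so it
vanishes for large $n$. Hence $\kappa(g,\cdot)=e(a(g,\cdot))$ for a functional
with $a(g,T^n\cdot)\to0$. It is unique, since an integral functional with this
decay is zero. Therefore $a$ extends to a $T$-invariant bilinear form on $\R^d$.
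The symmetric form $A(g,h)=a(g,h)+a(h,g)$ is integral on $\Z^d$, because
$\kappa(g,h)\kappa(h,g)=1$.

Let $\R^d=E^s\oplus E^c\oplus E^u$ be the splitting corresponding to eigenvalues
of modulus $<1$, $=1$, $>1$, and denote components by subscripts. The decay
forces $a(g,\cdot)=0$ on $E^c\oplus E^u$. For $g\in E^s\oplus E^c$ and $h\in E^s$
we have $a(g,h)=a(T^ng,T^nh)\to0$. Thus
$$
a(g,h)=A(g_u,h)=A(g,h_s)=A(g_u,h_s),\qquad E^c\subset\ker A .
$$
The kernel of $A$ is a rational subspace, and an integer vector $g$ in it has
$\kappa(g,\cdot)=1$. So $A$ is non-degenerate and $T$ is hyperbolic. Let
$\Gamma\supset\Z^d$ be the lattice dual to $\Z^d$ with respect to $A$.

\smallskip
{\it Step 2: a periodic approximation.}
Fix a norm with $\|g\|=\max(\|g_s\|,\|g_u\|)$. From now on $n$ runs through the
multiples of the order of $T$ on $\Gamma/\Z^d$, and is so large that
$T^n|_{E^s}$ and $T^{-n}|_{E^u}$ have norm at most $1/2$. Put
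$$
q=(T^n-1)^{-1},\qquad |g|=\|qg\|,
$$
$$
B_n(g,h)=A(qg+g_s,h)=A(qg_u,h_s)+A(qg_s,T^{-n}h_u).
$$
The norm $|g|$ is within a factor 2 of $\max(\|g_s\|,\|T^{-n}g_u\|)$. The
$A$-adjoint of $q$ is $-q-1$, so $B_n$ is antisymmetric. Also $B_n\to0$
pointwise. The bicharacter $\omega_n=\omega\,e(B_n/2)$ has commutator
$$
\kappa_n(g,h)=\kappa(g,h)e(B_n(g,h))=e(A(qg,h)),
$$
whose radical is $G_n=(T^n-1)\Gamma\subset\Z^d$. Let $g\mapsto v_g$ be an
irreducible $\omega_n$-representation. Then $v_g$ is scalar for $g\in G_n$. So
the $v_g$ span a full matrix algebra $E_n$, and representatives of $\Z^d/G_n$
give an orthonormal basis of it. Hence
\begin{equation}\label{rate}
\frac1n\log\rank E_n=\frac1{2n}\log\frac{|\det(T^n-1)|}{[\Gamma:\Z^d]}
\longrightarrow\frac12\sum_{|\lambda_i|>1}\log|\lambda_i| .
\end{equation}

\smallskip
{\it Step 3: a map $E_n^{\otimes\Z}\to M_\omega$.}
Fix $r\in(0,1)$ so small that all non-zero vectors of $\Gamma$ have norm $>8r$.
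Constants in $O(\cdot)$ will not depend on $r$ or $n$. If $|g|,|h|\le r$, then
\begin{equation}\label{small}
B_n(g,h)=O(r^2),\qquad
\kappa(T^{nk}h,g)=e(A(T^{nk}h_u,g_s))=1+O(2^kr^2)\quad(k<0).
\end{equation}
Moreover, if a finite sum $\sum_kT^{nk}g_k$ vanishes, with $g_k\in\Z^d$ and
$|g_k|\le2r$, then all $g_k$ vanish. Indeed, the integer vector
$$
w_p=\sum_{k<p}T^{n(k-p)}g_k=-\sum_{k\ge p}T^{n(k-p)}g_k
$$
has unstable part of norm at most $8r$ by the first expression, and stable part
of norm at most $8r$ by the second. So $w_p=0$ for all $p$, and
$g_p=T^nw_{p+1}-w_p=0$.

Let $X(\rho)=\{g\in\Z^d:|g|\le\rho\}$. A ball of radius $r$ is covered by $9^d$
balls of radius $r/4$, so $\#X(r)\le9^d\#X(r/2)$. Choose an integer $J$ with
$(1-r)^J<9^{-d}$ and put $r'=r/(2J)$. By the pigeonhole principle there is
$\rho\in[r/2+r',r]$ with $\#X(\rho-r')\ge(1-r)\#X(\rho)$. For $X=X(\rho)$ we get
\begin{equation}\label{folner}
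\#(X\cap(X-g))\ge(1-r)\#X\qquad(g\in X(r')).
\end{equation}

Following \cite{V,N}, for a finite interval $I\subset\Z$ define a unital
completely positive map $\Sigma_I\colon\Mat(X)^{\otimes I}\to M_\omega$ by
$$
\Sigma_I(e_{xy})=(\#X)^{-\#I}U_xU_y^*,\qquad
U_x=\prod_{k\in I}\alpha^{nk}(u_{x_k})\quad(x,y\in X^I),
$$
with $k$ increasing from left to right. It preserves the trace by the
independence just proved. Adding a point at the right end of $I$ does not change
$\Sigma_I(b)$. Adding a point $k$ at the left end multiplies its $g$-th Fourier
coefficient by $(\#X)^{-1}\sum_{x\in X}\kappa(T^{nk}x,g)$, which tends to 1
exponentially as $k\to-\infty$. So the maps $\Sigma_I$ converge to a Markov map
$\Sigma$ on $\Mat(X)^{\otimes\Z}$, with $\Sigma S=\alpha^n\Sigma$.

The vectors $v_x$, $x\in X$, are orthonormal in $L^2(E_n)$. Compressing left
multiplication to their span gives a Markov map $\gamma\colon E_n\to\Mat(X)$,
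$\gamma(b)_{xy}=\tau(v_x^*bv_y)$. Put $\tilde\Psi=\Sigma\gamma^{\otimes\Z}$, and
let $\tilde\psi$ be its restriction to the zeroth factor. For $g\in X(r')$ the
entry $\gamma(v_g)_{xy}$ is $\omega_n(g,y)$ if $x=g+y$, and is zero otherwise,
since $G_n\cap X(3r)=\{0\}$. As $u_{g+y}u_y^*=\bar\omega(g,y)u_g$, it follows
from (\ref{small}) and (\ref{folner}) that
\begin{equation}\label{mult}
\tilde\psi(v_g)=(1+O(r))\,u_g\qquad(g\in X(r')),
\end{equation}
with a scalar factor. In particular
$\Delta_{\tilde\psi}(b)=O(\sqrt r)\|b\|_2$ for $b$ in
$V={\rm span}\{v_g:g\in X(r')\}$.

\smallskip
{\it Step 4: a subalgebra close to $V$.}
If the coset $g+G_n$ misses $X(r')$, then $\dist(qg,\Gamma)>r'$. Let
$h_1,\ldots,h_d$ be the standard basis. By compactness of $\R^d/\Gamma$ we then
have $\sum_i|\kappa_n(g,h_i)-1|^2\ge c$, with $c=c(r')>0$ independent of $n$.
Expanding $b\in E_n$ in the basis $(v_g)$ gives
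\begin{equation}\label{gap}
\dist_2(b,V)^2\le c^{-1}\sum_i\|[b,v_{h_i}]\|_2^2 .
\end{equation}
Since $M_\omega\cong R$, there is a unital matrix subalgebra $Q\subset M_\omega$
with $4\sum_i\dist_2(u_{h_i},Q)^2<cr$. We have $\omega_n\to\omega$, and each
$g\ne0$ lies outside $G_n$ for large $n$. So $u_g\mapsto(v_g)_n$ embeds
$M_\omega$ in $\prod_\U E_n$. Lift the matrix units of $Q$ to matrix units
$f_{st}\in E_n$. They span an algebra $Q_n$ whose unit $p_n$ has trace tending
to 1 along $\U$. Put
$$
F_n=Q_n'\cap p_nE_np_n,\qquad
\iota(b)=b+\tau_{F_n}(b)(1-p_n),\qquad\Psi_n=\tilde\Psi\iota^{\otimes\Z}.
$$
Here $F_n$ is a full matrix algebra and $\iota\colon F_n\to E_n$ is an
$o(1)$-isometric Markov map. The rates of the models $(F_n,\Psi_n)$ have the
limit (\ref{rate}).

The range of $\iota$ commutes with $Q_n$. By (\ref{gap}), for $\U$-almost all
$n$ we have $\dist_2(\iota(b),V)^2\le r$ whenever $\|b\|\le1$. Hence $\psi_n$ is
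$O(\sqrt r)$-isometric.

Now fix $g$, and take any integers $j_n\in[\sqrt n,n-\sqrt n]$. Then
$|T^{j_n}g|\to0$, so $\kappa_n(T^{j_n}g,h)\to1$ for every $h$. Thus the sequence
$v=v_{T^{j_n}g}$ commutes with $Q$ in the ultraproduct. It is therefore
$o(1)$-close in $\|\cdot\|_2$ to $\sum_sf_{s1}vf_{1s}\in F_n$. By (\ref{d1}),
(\ref{d2}) and (\ref{mult}),
$\lim_\U\Delta_{\psi_n^*}(\alpha^{j_n}u_g)=O(\sqrt r)$. Since the $j_n$ were
arbitrary, $\lim_\U\err_{\Psi_n}(u_g)=O(\sqrt r)$.

Letting $r\to0$ and choosing $n$ diagonally, we obtain models satisfying (A) and
(B), with rates tending to the limit in (\ref{rate}). Theorem 2 applies.
\end{pf}

\bigskip

\section{Proof of the criterion}
We shall improve an equivariant Markov map between two systems step by step
until it becomes an isomorphism. The first lemma does this on one block. It is
a variant of Haagerup's theorem \cite{H}; what matters here is that $\delta$
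does not depend on the number of operators.

\begin{stat}{Lemma 1}
For every $\eps>0$ there is $\delta>0$ with the following property. Let $P$ be a
finite-dimensional algebra, $F$ a full matrix algebra,
$\iota,\Lambda\colon P\to F$ Markov maps, and $a_i\in P$, $b_i\in F$ finite
families of contractions. If $\iota$ is $\delta$-isometric and
$\rms_id_\Lambda(a_i,b_i)\le\delta$, then
$\rms_id_{(\Ad w)\iota}(a_i,b_i)<\eps$ for some unitary $w\in F$.
\end{stat}

\begin{pf}
Suppose there is a sequence of counterexamples with $\delta=\delta_k\to0$. We
mostly suppress $k$. Put $x_i=\iota(a_i)$ and $\Phi=\Lambda\iota^*$, so that
$\rms_id_\Phi(x_i,b_i)\le2\delta$. By (\ref{d1}), to reach a contradiction it is
enough to find unitaries with $\lim_\U\rms_i\|wx_i-b_iw\|_2=0$. We may add the
pairs $(x_i^*,b_i^*)$ to the family. Put $z_i=\diag(b_i,x_i)$ and
$$
{\cal C}=\Bigl\{(c_k)\in\prod\nolimits_\U\Mat_2(F_k):
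 \ \lim_\U\rms_i\|[c_k,z_i]\|_2=0\Bigr\}.
$$
This is a $*$-algebra with $\|\cdot\|_2$-closed unit ball, hence a von Neumann
algebra. It contains $e_{11}$ and $e_{22}$. An equivalence between them in
${\cal C}$ has the form $we_{12}$, and $w$ lifts to the required unitaries. By
the comparison theorem it suffices to prove $\tau(c')=\tau(c'')$ for every
central projection $c=\diag(c',c'')$ of ${\cal C}$. Represent $c',c''$ by
sequences of contractions. It is enough to show that
$\beta=\lim_\U d_\Phi(c'',c')$ is zero. Suppose $\beta>0$.

Write $\Phi=\sum_sK_s\cdot K_s^*$, so that $\sum K_sK_s^*=\sum K_s^*K_s=1$. Let
$K=\sum g_sK_s$ with independent standard complex Gaussians $g_s$, and put
$H=Ke_{12}+K^*e_{21}$. Direct computation gives
$$
\E\|[H,\diag(y,x)]\|_2^2=d_\Phi(x,y)^2,\qquad\E\,\tau(H^4)=2 .
$$
Let $H_C=\max(-C,\min(H,C))$. Then $\E\|H-H_C\|_2^2\le2/C^2$. Since truncation
is 1-Lipschitz, $\|[H_C,z]\|_2\le\|[H,z]\|_2$ for all $z$. Fix
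$C>4\sqrt2/\beta$. For $\U$-almost all $k$,
$$
\E\Bigl(\|[H_C,c]\|_2^2-\delta^{-1}\bigl(\rms_i\|[H_C,z_i]\|_2\bigr)^2\Bigr)
\ge\beta^2/4-4\delta>\beta^2/8 .
$$
Some value of $H_C$ therefore satisfies both $\|[H_C,c]\|_2^2>\beta^2/8$ and
$\rms_i\|[H_C,z_i]\|_2\le2C\sqrt\delta$. These values define an element of
${\cal C}$ which does not commute with $c$, a contradiction.
\end{pf}

Maps $\iota$ as in the lemma exist as soon as $F=\Mat_D$ is large enough. Let
$t_P$ be the central element of $P$ whose value on each summand is the trace of
a minimal projection. Representing the summands with multiplicities
$\lfloor t_PD\rfloor$ gives a homomorphism $\iota_0\colon P\to F$ with
$\tau\iota_0\le\tau$. Put $\iota=\iota_0+\chi(\cdot)(1-\iota_0(1))$, where $\chi$
is the state proportional to $\tau-\tau\iota_0$ (any state if this is zero).
This is a Markov map, and
\begin{equation}\label{fit}
\Delta_\iota(a)^2\le\tau(1-\iota_0(1))\le\tau\bigl(\min(1,(t_PD)^{-1})\bigr)
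\qquad(\|a\|\le1).
\end{equation}

Maps defined block by block intertwine only powers of the automorphisms. To
restore equivariance we need a clock which can be read inside the target system
and which hardly disturbs it.

\begin{stat}{Lemma 2}
Let $(N,\beta)$, $N\ne\C1$, have a sequence of models satisfying {\rm(A)}. For
any $n\ge1$, finite $\Omega\subset N$ and $\eta>0$ there are an automorphism
$\sigma$ of a probability space $Y$, a measurable map $\varphi\colon Y\to\Z/n$
and an equivariant Markov map $\Theta\colon N\otimes L^\infty(Y)\to N$ such that
$$
\P(\varphi\circ\sigma\ne\varphi+1)<\eta,\qquad
\Delta_\Theta(1\otimes1_{\{\varphi=s\}})<\eta,\qquad
d_\Theta(y\otimes1,y)<\eta
$$
for all $s\in\Z/n$ and $y\in\Omega$.
\end{stat}

\begin{pf}
Here $\sigma$ acts on functions by composition. It suffices to find $t$, with
$t/\pi$ irrational, such that for all $\Omega$ and $\eta$ there are
$Y,\sigma,\Theta$ and a unitary $v\in L^\infty(Y)$ with
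\begin{equation}\label{clock}
\|v\circ\sigma-e^{it}v\|_2<\eta,\qquad\Delta_\Theta(1\otimes v)<\eta,\qquad
d_\Theta(y\otimes1,y)<\eta\quad(y\in\Omega).
\end{equation}
Indeed, as $\eta\to0$ the law of $v$ tends to Lebesgue measure. Both
$\|f(v)\circ\sigma-f(e^{it}v)\|_2$ and, by (\ref{d3}),
$\Delta_\Theta(1\otimes f(v))$ tend to zero for trigonometric polynomials $f$,
hence for all Riemann integrable $f$. Choose an integer $p\ne0$ with $e^{ipt}$
close to $e^{2\pi i/n}$, divide $\T$ into $n$ equal arcs, and let $\varphi$ be
the number of the arc containing $v^p$.

\smallskip
{\it The frequency.}
Fix a non-zero $x\in N$ of trace zero. In the bimodule of $\Psi_k$ consider the
three sequences $x[j]\xi$, $\xi\beta^j(x)$ and $x[j]\xi-\xi\beta^j(x)$. For each
of them, say $(r_j)$, the product $\langle r_{j+m},r_j\rangle$ is $n_k$-periodic
in $j$. Its mean over $j$ is positive definite in $m$, so it defines a measure on
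the circle. Call these measures $\mu_k$, $\mu$ and $\nu_k$. By the
Fej\'er--Lebesgue theorem, for almost every $t$,
$$
\frac1{\#J}\Bigl\|\sum_{j\in J}e^{-ijt}r_j\Bigr\|^2
$$
tends to the density of the absolutely continuous part of the measure at $t$, as
the length of the interval $J$ tends to infinity. The position of $J$ is
irrelevant, since it affects the norm of the sum only by $O(n_k)$.

The measure $\mu_k$ has finitely many non-zero Fourier coefficients, $\nu_k$ has
mass $\err_{\Psi_k}(x)^2\to0$, and $\mu\le2\mu_k+2\nu_k$. So $\mu$ is absolutely
continuous. Pass to a subsequence for which the densities $\nu_k'$ tend to zero
almost everywhere. We can then fix $t$, with $t/\pi$ irrational, at which all
the above limits hold, $\mu'(t)>0$ and $\nu_k'(t)\to0$. Rescale $x$ so that
$\mu'(t)=1$. By the triangle inequality $\mu_k'(t)\to1$.

\smallskip
{\it White noise.}
Choose multiples $K_k$ of $n_k$ with $e^{iK_kt}\to1$. For a bounded interval
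$I\subset\R$ put
$$
X_k(I)=K_k^{-1/2}\sum_{j\in K_kI}e^{-ijt}x[j],\qquad
X_k'(I)=K_k^{-1/2}\sum_{j\in K_kI}e^{-ijt}\beta^j(x).
$$
If $K_k$ grows fast enough then, uniformly over intervals of bounded length,
$d_{\Psi_k}(X_k(I),X_k'(I))\to0$, the squared 2-norms of $X_k(I)$ and $X_k'(I)$
tend to $|I|$, and $\tau(X_k(I)^2)\to0$. The last assertion holds because, for
each $k$, the sums of $e^{-2ibn_kt}$ over intervals of integers $b$ are bounded.

Extend $X_k,X_k'$ linearly to complex step functions $f$. Each $X_k(f)$ is a sum
of $O(K_k/n_k)$ elements of trace zero and norm $O(n_kK_k^{-1/2})$, lying in
different tensor factors. We may assume $n_k^2K_k^{-1/2}\to0$. Expanding to
second order in each factor, and using that $\tau$ is a trace, we get
$$
\tau\bigl(e^{i\,{\rm Re}\,X_k(f_1)}\cdots e^{i\,{\rm Re}\,X_k(f_l)}\bigr)
\longrightarrow\exp\bigl(-\tfrac14\|f_1+\ldots+f_l\|_{L^2(\R)}^2\bigr).
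$$
Let $W$ be standard complex white noise on $\R$, and ${\cal G}$ the algebra of
its bounded measurable functions. The last formula shows that
$e^{i\,{\rm Re}\,W(f)}\mapsto(e^{i\,{\rm Re}\,X_k(f)})_k$ extends to a
trace-preserving embedding $\pi\colon{\cal G}\to\prod_\U F_k^{\otimes\Z}$. Let
$\Psi$ be the ultraproduct of the $\Psi_k$, and $\pi'=\Psi\pi$. Then $\pi'$ sends
$e^{i\,{\rm Re}\,W(f)}$ to the unitary $(e^{i\,{\rm Re}\,X_k'(f)})_k$. So it is
also an embedding, and
$$
d_\Psi(\pi(G),\pi'(G'))=\|G-G'\|_2\qquad(G,G'\in{\cal G}).
$$
Let $\gamma_{s,z}$, for $s\in\R$ and $z\in\T$, be the automorphism of ${\cal G}$
given by $W(I)\mapsto zW(I+s)$. We have
$\beta^jX_k'(I)=e^{ijt}X_k'(I+j/K_k)$. So if $j_k/K_k\to s$ and $e^{ij_kt}\to z$
along $\U$, then $(\beta^{j_k})_k\,\pi'=\pi'\gamma_{s,z}$. In the same way
$(S^{K_k/n_k})_k\,\pi=\pi\gamma_{1,1}$.

\smallskip
{\it Rare markers.}
The process $Z(s)=W([s-1,s))$ is stationary and has continuous paths. Given a
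level $H>0$, let $\ell(s)$ be the last time $s'\le s$ with $|Z(s')|\ge H$, and put
$V(s)=Z(\ell(s))/|Z(\ell(s))|$. Then $\gamma_{s,z}V(0)=zV(s)$.

Fix integers $L,q>1$. For $b\in\Z$, let $\zeta_b$ be the value of $Z/|Z|$ at the
last time in $[bL+1,(b+1)L]$ at which $|Z|\ge H$, rounded to the nearest $q$-th
root of unity. If there is no such time, let $\zeta_b=0$. The variable $\zeta_b$
depends only on the noise in $[bL,(b+1)L)$. Let $U$ be the last non-zero
$\zeta_b$ with $b<0$.

Put $\epsilon=\P(\max_{[0,L]}|Z|\ge H)$. Then $\P(\zeta_0\ne0)\le\epsilon$, and
$\P(\ell(s)\ne\ell(0))\le\epsilon$ for $s\in[0,L]$. If $s$ is chosen uniformly in
$[0,L)$, then $\ell(s)$ is uniform modulo $L$, by stationarity. So
$\P(\ell(0)\in(0,1)+L\Z)\le L^{-1}+\epsilon$. Outside this event $U$ is the
rounding of $V(0)$. Taking $q$ and $L$ large, and then $H$ large, we make
$\epsilon$ as small as we wish and obtain
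$$
\|U-V(s)\|_2<\eta/2\qquad(0\le s\le L).
$$

Put $m_k=LK_k$, and let $C_k$ be the product of the factors of $F_k^{\otimes\Z}$
with indices in $[0,m_k/n_k)$. Thus $F_k^{\otimes\Z}=C_k^{\otimes\Z}$. Lift the
projections $\pi(1_{\{\zeta_0=c\}})$ to partitions of unity $(p_c)_c$ by
projections of $C_k$. The translates of $(p_c)_c$ form a classical independent
process, with algebra $L^\infty(Y_k)\subset C_k^{\otimes\Z}$. Let $U_k$ be its
last non-zero value before time 0. Then $(U_k)_k=\pi(U)$, because the waiting
time for a non-zero value has a geometric tail, uniformly along $\U$. Let
$(w_k)_k$ represent $\pi'(V(0))$. For any integers $j_k\in[0,m_k)$, and $s,z$ as
above,
$$
\lim_\U d_{\Psi_k}(e^{ij_kt}U_k,\beta^{j_k}w_k)=\|zU-zV(s)\|_2<\eta/2 .
$$
So there are arbitrarily large $k$ for which $\tau(1-p_0)<2\epsilon$ and
\begin{equation}\label{read}
d_{\Psi_k}(e^{ijt}U_k,\beta^jw_k)<\eta\qquad(0\le j<m_k).
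\end{equation}
Fix such a $k$ and write $m=m_k$.

\smallskip
{\it Writing the markers.}
Give the values $c$ the probabilities $\tau(p_c)$. For $a\in C_k$ put
$$
\vartheta(a\otimes1_c)=\tau(a)p_c\quad(c\ne0),\qquad
\vartheta(a\otimes1_0)=\tau(p_0)\,p_0ap_0+\tau(a(1-p_0))\,p_0 .
$$
This is a Markov map. It satisfies $\vartheta(1\otimes1_c)=p_c$ for all $c$, and
$\|\vartheta(a\otimes1)-a\|_2\le5\sqrt{2\epsilon}\,\|a\|$. The Markov map
$$
\Theta_0=\Psi_k\,\vartheta^{\otimes\Z}(\Psi_k^*\otimes{\rm id})\colon
N\otimes L^\infty(Y_k)\to N
$$
intertwines $\beta^m\otimes S'$ with $\beta^m$, where $S'$ is the shift of
$L^\infty(Y_k)$. It agrees with $\Psi_k$ on $1\otimes L^\infty(Y_k)$.

Let $Y$ be the tower of height $m$ over $Y_k$. That is, $L^\infty(Y)$ consists of
the sequences $(f_j)_{j\in\Z}$ in $L^\infty(Y_k)$ with $f_{j+m}=S'f_j$, and
$(f\circ\sigma)_j=f_{j+1}$. Put
$$
\Theta(y\otimes f)=\frac1m\sum_{j=0}^{m-1}\beta^{-j}\Theta_0(\beta^jy\otimes f_j),
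\qquad v_j=e^{ijt}U_k\quad(0\le j<m).
$$
Then $\Theta$ is equivariant and $\|v\circ\sigma-e^{it}v\|_2\le2m^{-1/2}$. By
(\ref{read}), $d_\Theta(1\otimes v,w_k)<\eta$. By (\ref{d2}),
$d_\Theta(y\otimes1,y)\le2\,\err_{\Psi_k}(y)+O(\epsilon^{1/4})\|y\|$. For small
$\epsilon$ and large $k$ this gives (\ref{clock}).
\end{pf}

\begin{stat}{Lemma 3}
Let $(M,\alpha)$ and $(N,\beta)$, $N\ne\C1$, have sequences of models satisfying
{\rm(A)}. Let $\Phi_0\colon M\to N$ be a Markov map with
$\Phi_0\alpha^n=\beta^n\Phi_0$, and put $\Phi_s=\beta^{-s}\Phi_0\alpha^s$ for
$s\in\Z/n$. For finite sets $\Omega\subset M$, $\Omega'\subset N$ and $\eta>0$
there is an equivariant Markov map $\Phi'\colon M\to N$ such that, for
$x\in\Omega$ and $y\in\Omega'$,
$$
d_{\Phi'}(x,y)<\rms_sd_{\Phi_s}(x,y)+\eta,\qquad
\Delta_{\Phi'}(x)<\rms_s\Delta_{\Phi_s}(x)+\eta .
$$
\end{stat}

\begin{pf}
We may assume that the sets consist of contractions and that
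$\Phi_s(\Omega)\subset\Omega'$ for all $s$. Grouping consecutive tensor factors
multiplies the length of a model and does not increase $\err$. So for $\gamma>0$
there are models $(F,\Psi)$ of $M$ and $(F',\Psi')$ of $N$, of a common length
$L$ divisible by $n$, with errors less than $\gamma$ on $\Omega$ and $\Omega'$.
Apply Lemma 2 to $n$, $\Omega'$ and $\gamma'=\gamma^2/L$. For $\upsilon\in Y$ put
$$
\Xi_\upsilon=\Psi'\Bigl(\bigotimes_{b\in\Z}
 \psi'^*\,\Phi_{\varphi(\sigma^{bL}\upsilon)}\,\psi\Bigr)\Psi^* .
$$
These maps form a Markov map $\Xi_0\colon M\to N\otimes L^\infty(Y)$ which
intertwines the $L$-th powers of $\alpha$ and $\beta\otimes\sigma$. Hence
$\Xi=\frac1L\sum_{j=0}^{L-1}(\beta\otimes\sigma)^{-j}\Xi_0\alpha^j$ is
equivariant. By (\ref{d2}),
$$
d_{\Xi_\upsilon}(\alpha^jx,\beta^jy)\le
2\Delta_{\psi^*}(\alpha^jx)+d_{\Phi_{\varphi(\upsilon)+j}}(x,y)
+2\Delta_{\psi'^*}(\beta^jy).
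$$
Outside a set of measure at most $\gamma^2$ we have
$\varphi(\sigma^j\upsilon)=\varphi(\upsilon)+j$ for all $0\le j<L$. Thus for
$x\in\Omega$, any $y_s\in\Omega'$ and
$\tilde y=\sum_sy_s\otimes1_{\{\varphi=s\}}$,
$$
d_\Xi(x,\tilde y)\le\rms_sd_{\Phi_s}(x,y_s)+6\gamma .
$$
Put $\Phi'=\Theta\Xi$, with $\gamma$ small. Taking all $y_s$ equal to $y$ gives
the first inequality. For the second take $y_s=\Phi_s(x)$, and use
$\Delta_{\Phi'}(x)\le d_\Xi(x,\tilde y)+\Delta_\Theta(\tilde y)$. The last term
is at most $2n\gamma'$ by (\ref{d3}).
\end{pf}

Say that a system is {\it of class $h$} if it has a sequence of models as in
Theorem 2 whose rates tend to $h$.

\begin{stat}{Lemma 4}
For every $\eps>0$ there is $\delta>0$ with the following property. Let
$(M,\alpha)$ and $(N,\beta)$ be non-trivial systems of the same class
$h\in(0,\infty]$. Let $\Phi\colon M\to N$ be an equivariant Markov map, and
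$x_i\in M$, $y_i\in N$ finite families of contractions with
$\rms_id_\Phi(x_i,y_i)<\delta$. Then for every finite $\Omega\subset M$ and
$\eta>0$ there is an equivariant Markov map $\Phi'\colon M\to N$ with
$$
\rms_id_{\Phi'}(x_i,y_i)<\eps,\qquad\Delta_{\Phi'}(x)<\eta\quad(x\in\Omega).
$$
\end{stat}

\begin{pf}
Let $2\delta$ be the constant of Lemma 1 for $\eps/2$, and let
$0<\gamma<\min(\delta/3,1/4)$. We may assume that $\Omega$ consists of
contractions and contains the $x_i$. Choose a model $(F,\Psi)$ of $M$, of length
$l$, with errors less than $\gamma$ on $\Omega$ and with
$(1-\gamma)l^{-1}\log\rank F<h$. Then choose a model $(F',\Psi')$ of $N$, of
length $n>l/\gamma$, with errors less than $\gamma$ on the $y_i$ and with $\psi'$
$\gamma$-isometric. Put $m=\lfloor(1-\gamma)n/l\rfloor$. If the second model is
far enough along its sequence, (\ref{fit}) gives a $\gamma$-isometric Markov map
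$F^{\otimes m}\to F'$.

Let $J_b$ be the union of the first $m$ intervals $[cl,(c+1)l)$ contained in
$[bn,(b+1)n)$. Thus $\#J_b\ge(1-2\gamma)n$. Let $P_b\subset F^{\otimes\Z}$ be the
product of the corresponding $m$ factors, $F_b'$ the $b$-th factor of
$F'^{\otimes\Z}$, and
$$
\Lambda_b=E_{F_b'}\Psi'^*\Phi\Psi|_{P_b},
$$
where $E$ denotes conditional expectation. By (\ref{d2}) and the equivariance of
$\Phi$,
$$
\rms_{i,\ j\in J_b}d_{\Lambda_b}(x_i[j],y_i[j])\le\gamma+\delta+2\gamma<2\delta .
$$
Lemma 1 gives $\gamma$-isometric Markov maps $\rho_b\colon P_b\to F_b'$ for which
the same mean is less than $\eps/2$. Choose them for $0\le b<l$ and extend
periodically. Put
$$
\Phi_0=\Psi'\Bigl(\bigotimes_b\rho_b\Bigr)E_{\otimes_bP_b}\Psi^* .
$$
Then $\Phi_0\alpha^{nl}=\beta^{nl}\Phi_0$. Use (\ref{d2}) for $j\in\bigcup J_b$,
and the trivial bound for the other $j$. This gives
$$
\rms_{i,\ 0\le j<nl}d_{\Phi_0}(\alpha^jx_i,\beta^jy_i)\le\eps/2+O(\sqrt\gamma).
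$$
For $x\in\Omega$ and $j\in J_b$ we likewise have
$\Delta_{\Phi_0}(\alpha^jx)\le d_\Psi(x[j],\alpha^jx)+2\gamma$, since $\rho_b$
and $\psi'$ are $\gamma$-isometric. So
$\rms_{0\le j<nl}\Delta_{\Phi_0}(\alpha^jx)=O(\sqrt\gamma)$. The constants are
absolute. Take $\gamma$ small and apply Lemma 3.
\end{pf}

It remains to find models for the shifts themselves. Their local algebras have
centres, which must be removed.

\begin{stat}{Lemma 5}
Let $(M,\alpha)$ be a system and $A_n\subset M$ finite-dimensional unital
subalgebras whose translates generate $M$. Suppose that
$\alpha^j(A_l)\subset A_n$ for $0\le j\le n-l$, and that for each $n$ the
algebras $\alpha^{bn}(A_n)$, $b\in\Z$, commute and are independent. Suppose also
that $A_n$ has $e^{o(n)}$ simple summands, and that
$\|\frac1n\log t_{A_n}+h\|_1\to0$ for some $h\in(0,\infty)$. Then $(M,\alpha)$ is
of class $h$.
\end{stat}

\begin{pf}
Fix $\gamma\in(0,1/2)$ and $l$ so large that $-\tau(\log t_{A_l})<(1+\gamma)hl$.
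Let $n\to\infty$, and put
$$
m=\lfloor(1-2\gamma)n/l\rfloor,\qquad
P=\bigotimes_{b=0}^{m-1}\alpha^{bl}(A_l)\subset A_n,\qquad
F=\Mat_{\lfloor e^{(1-\gamma)hn}\rfloor}.
$$
By the law of large numbers and (\ref{fit}) there is an $o(1)$-isometric Markov
map $\iota\colon P\to F$. Outside a set of total trace $o(1)$, the minimal
central projections $z$ of $A_n$ satisfy $\tau(z)=e^{-o(n)}$ and
$\rank A_nz=e^{hn+o(n)}$, uniformly. Call these $z$ good. For them (\ref{fit})
gives $o(1)$-isometric Markov maps $F\to A_nz$.

The traces $\tau$ and $\tau(z\,\cdot)/\tau(z)$ on $P$ correspond to measures
$\mu$ and $\mu_z$ on the spectrum of the centre of $P$. Here $\mu$ is a product
of $m$ measures, and $\mu_z\le\mu/\tau(z)$. So for good $z$ the relative entropy
$D(\mu_z\|\mu)$ is $o(n)$. By Marton's inequality \cite{M} there is a coupling
$(c,c')$ of $\mu$ and $\mu_z$ with
$$
\frac1m\sum_b\P(c_b\ne c_b')\le\bigl(D(\mu_z\|\mu)/2m\bigr)^{1/2}=o(1).
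$$
Map the summand $c$ of $P$ to the summand $c'$ by the identity in the tensor
factors where $c_b=c_b'$, and by the normalized trace in the others. Averaging
over $c$ given $c'$ defines a Markov map $\Lambda_z\colon P\to Pz\subset A_nz$.
For a contraction $a$ in the $b$-th factor,
$d_{\Lambda_z}(a,az)^2\le4\P(c_b\ne c_b')$.

Apply Lemma 1 to $\Lambda_z\iota^*$ and the pairs $(\iota(a),az)$, where $a$ runs
through the $m$ translates of a fixed basis of $A_l$ made of contractions. We
obtain $o(1)$-isometric Markov maps $\rho_z\colon F\to A_nz$ with
$\rms_ad_{\rho_z}(\iota(a),az)=o(1)$. For the other $z$ put
$\rho_z=\tau(\cdot)z$. Then $\psi=\bigoplus_z\rho_z\colon F\to A_n$ is
$o(1)$-isometric, and $\Psi=\psi^{\otimes\Z}$ is a model of length $n$. For every
$a\in A_l$ we have $\rms_{0\le b<m}\Delta_{\psi^*}(\alpha^{bl}a)\to0$. So for a
contraction $x$ in a translate of $A_{l_0}$,
$$
\limsup_n\err_\Psi(x)^2\le2\gamma+l_0/l .
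$$
Now let $\gamma\to0$ and $l\to\infty$, and take a diagonal sequence.
\end{pf}

\begin{pf}[Proof of Theorem 2]
For a Connes--St{\o}rmer shift of entropy $h$, let $A_n$ be spanned by the matrix
units on $[0,n)$. It has at most $(n+1)^r$ summands, and $t_{A_n}$ is the
probability of a word. So Lemma 5 shows that the shift is of class $h$. The
subalgebras $\Mat_{2^k}^{\otimes k}\subset R^{\otimes k}$ show that the shift on
$R^{\otimes\Z}$ is of class $\infty$. This proves necessity.

Conversely, let $(M,\alpha)$ have models as in the theorem, and let
$h\in[0,\infty]$ be a limit point of their rates. We first check that $h>0$. By
(A) there are a model $(F,\Psi)$, of length $l$, and a self-adjoint contraction
$a\in F$ with $\tau(a)=0$ and $x=\psi(a)\ne0$. Put $\Lambda=\psi_k^*\Psi$,
$D=\rank F_k$, and $a_b=S^ba$ for $0\le b<m=\lfloor n_k/l\rfloor$. Let
$f_c=\sum c_ba_b$ with $c\in[-1,1]^m$. Any state $\chi$ on $F_k$ satisfies
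$\chi\le D\tau$, so
$$
e^{s\chi\Lambda(f_c)}\le\chi\Lambda(e^{sf_c})\le D\tau(e^{sf_c})\le De^{ms^2/2}
\qquad(s\in\R).
$$
Hence $\|\Lambda(f_c)\|\le(2m\log D)^{1/2}$. If $p_c$ are the joint spectral
projections of the $a_b$, then
$$
\sum_b\|\Lambda(a_b)\|_2^2=\sum_c\tau(\Lambda(p_c)\Lambda(f_c))
\le(2m\log D)^{1/2}.
$$
By (A) the left side is $m\|x\|_2^2-o(m)$. So $h\ge\|x\|_2^4/(2l)>0$.

Let $(N,\beta)$ be a Bernoulli shift of entropy $h$. We construct a conjugacy by
the usual approximate intertwining. Put $M_k=M$ for even $k$ and $M_k=N$ for odd
$k$. We choose finite sets $\Omega_k$ of contractions in $M_k$ and equivariant
Markov maps $\Phi_k\colon M_k\to M_{k+1}$. We require $\Delta_{\Phi_k}<\delta_k'$
on $\Omega_k$, where $\delta_k'$ is the constant of Lemma 4 for
$\eps=2^{-k}(\#\Omega_k)^{-1/2}$.

Start with $\Omega_0=\{1\}$ and $\Phi_0=\tau(\cdot)1$. Let $\Omega_{k+1}$ contain
$\Phi_k(\Omega_k)$, the set $\Omega_{k-1}$ if $k\ge1$, and the first $k$ terms of
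a fixed $\|\cdot\|_2$-dense sequence in the unit ball of $M_{k+1}$. Apply Lemma 4
to $\Phi_k^*$ and the pairs $(\Phi_k(x),x)$, $x\in\Omega_k$. It provides
$\Phi_{k+1}$ with $\Delta_{\Phi_{k+1}}<\delta_{k+1}'$ on $\Omega_{k+1}$ and
$$
\|\Phi_{k+1}\Phi_k(x)-x\|_2<2^{-k}\qquad(x\in\Omega_k).
$$
Comparing both $\Phi_{k+2}(x)$ and $\Phi_k(x)$ with
$\Phi_{k+2}\Phi_{k+1}\Phi_k(x)$, we get $\|\Phi_{k+2}(x)-\Phi_k(x)\|_2<2^{1-k}$
on $\Omega_k$. So $\Phi_{2k}$ and $\Phi_{2k+1}$ converge pointwise to mutually
inverse equivariant Markov maps. These preserve $\|\cdot\|_2$, so they give
equality in the Schwarz inequality and are $*$-isomorphisms.

Thus $(M,\alpha)$ is Bernoulli of entropy $h$. Since $h$ was an arbitrary limit
point, the rates converge.
\end{pf}

\begin{stat}{Corollary}
A system is Bernoulli if one of its powers $\alpha^p$, $p\ge1$, is Bernoulli, or
if it is generated by an increasing sequence of Bernoulli subsystems.
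\end{stat}

Indeed, a model of length $n$ for $\alpha^p$ is a model of length $np$ for
$\alpha$, and (A) and (B) carry over. In the second case one takes a diagonal
sequence of models of the subsystems.

\bigskip

\section{Classical subsystems}
The equivalence of (i) and (ii) in Theorem 1 depends on the algebraic form of
$\alpha$. Non-Bernoulli K-systems of type III$_1$ were constructed in \cite{GN}.
An example of type II$_1$ comes from the following observation.

\begin{stat}{Proposition}
Let ${\cal A}$ be an invariant abelian subalgebra of a Bernoulli system. Then
every finite partition $(p_s)$ in ${\cal A}$ generates a classical Bernoulli
process.
\end{stat}

\begin{pf}
Let $A_n$ be the algebra of the sites $[0,n)$, and $C_n$ the algebra generated by
the $\alpha^j(p_s)$, $0\le j<n$. The Markov map
$$
\Phi=E_{\cal A}\,(E_{A_n}|_{C_n})^{\otimes\Z}\colon C_n^{\otimes\Z}\to{\cal A}
$$
defines an $n$-periodic coupling of the process with the concatenation of
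independent copies of its $n$-blocks. The probability of disagreement at time
$j\in[0,n)$ is
$$
\tfrac12\sum_sd_\Phi(\alpha^jp_s,\alpha^jp_s)^2
\le2\sum_s\|\alpha^jp_s-E_{A_n}\alpha^jp_s\|_2^2 .
$$
Its mean over $j$ tends to zero as $n\to\infty$. This is almost block
independence, which by \cite{Sh} characterizes the factors of independent
processes. These are Bernoulli \cite{O}.
\end{pf}

\begin{stat}{Theorem 3}
The hyperfinite {\rm II}$_1$-factor has an automorphism of finite entropy which
is an entropic K-system and is not Bernoulli.
\end{stat}

\begin{pf}
Let $X=\{\pm1\}^\Z\times\{\pm1\}^\Z$ with the uniform product measure, and let
$U(x,c)=(\sigma x,\sigma^{x_0}c)$, where $\sigma$ is the left shift. Put $w_0=0$
and $w_{j+1}-w_j=x_j$. The process $\xi_j=(x_j,c_{w_j})$ generates, since the
walk visits every site. It is not Bernoulli by Kalikow's theorem \cite{Kal}.

Let a finitely supported permutation $\pi$ of $\Z$ act on $X$ by
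$$
(x,c)\mapsto(\pi x,\sigma^kc),\qquad k=\sum_{i<0}((\pi x)_i-x_i).
$$
This action preserves the measure. The transposition $s_j$ of $j-1$ and $j$
changes only $\xi_{j-1}$ and $\xi_j$, and $U^{-1}s_jU=s_{j+1}$. The action is
ergodic: by the Hewitt--Savage law on the two half-lines an invariant function
depends only on $c$, and then $s_0$ makes it $\sigma^2$-invariant. The group is
locally finite, so the algebra $M$ of the orbit equivalence relation is
isomorphic to $R$. The map $U$ induces an automorphism $\alpha$ of $M$. By the
Proposition, applied to $L^\infty(X)$, it is not Bernoulli.

Let $N_j\subset M$ be generated by $s_j$ and the functions of $\xi_j$. These
algebras generate $M$, $\alpha(N_j)=N_{j+1}$, and $N_i$ commutes with $N_j$ when
$|i-j|\ge2$. Put $M_0=\bigvee_{j\le0}N_j$. Then $M_0\subset\alpha(M_0)$, the union
of the algebras $\alpha^{-n}(M_0)'\cap\alpha^n(M_0)$ is weakly dense, and
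$\bigcap_n\alpha^n(M_0)$ is central, hence trivial. By \cite{GN} these three
properties imply the K-property.

Finally, partition $X$ by $x_{-1},\ldots,x_n$ and the values $c_{w_{-1}+i}$,
$|i|\le n+2$. Together with $s_0,\ldots,s_n$ the atoms generate a
finite-dimensional algebra in which they are minimal projections. It contains
$N_0,\ldots,N_n$ and has rank $2^{3n+O(1)}$. By the Kolmogorov--Sinai theorem of
\cite{CS} the entropy of $\alpha$ is at most $3\log2$.
\end{pf}

We leave open whether every non-trivial invariant subfactor of a Bernoulli system
is Bernoulli. Condition (A) passes to such a subfactor through the conditional
expectation, but it is not clear that (B) does.

\bigskip

\begin{thebibliography}{99}

\bibitem{BN} F.~Benatti, H.~Narnhofer, {\it Strong asymptotic abelianess for
entropic K-systems}, Commun. Math. Phys. {\bf136} (1991), 231--250.

\bibitem{CS} A.~Connes, E.~St{\o}rmer, {\it Entropy for automorphisms of
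II$_1$ von Neumann algebras}, Acta Math. {\bf134} (1975), 289--306.

\bibitem{GN} V.Ya.~Golodets, S.V.~Neshveyev, {\it Non-Bernoullian quantum
K-systems}, Commun. Math. Phys. {\bf195} (1998), 213--232.

\bibitem{H} U.~Haagerup, {\it A new proof of the equivalence of injectivity and
hyperfiniteness for factors on a separable Hilbert space}, J. Funct. Anal.
{\bf62} (1985), 160--201.

\bibitem{Kal} S.~Kalikow, {\it $T,T^{-1}$ transformation is not loosely
Bernoulli}, Ann. of Math. {\bf115} (1982), 393--409.

\bibitem{Kat} Y.~Katznelson, {\it Ergodic automorphisms of $\T^n$ are Bernoulli
shifts}, Israel J. Math. {\bf10} (1971), 186--195.

\bibitem{M} K.~Marton, {\it A simple proof of the blowing-up lemma}, IEEE Trans.
Inform. Theory {\bf32} (1986), 445--446.

\bibitem{Nar} H.~Narnhofer, {\it Quantized Arnold cat maps can be entropic
K-systems}, J. Math. Phys. {\bf33} (1992), 1502--1510.

\bibitem{NT1} H.~Narnhofer, W.~Thirring, {\it Quantum K-systems}, Commun. Math.
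Phys. {\bf125} (1989), 565--577.

\bibitem{NT2} H.~Narnhofer, W.~Thirring, {\it C$^*$-dynamical systems that are
asymptotically highly anticommutative}, Lett. Math. Phys. {\bf35} (1995),
145--154.

\bibitem{N} S.V.~Neshveyev, {\it On the K-property of quantized Arnold cat maps},
arXiv:math/0002080.

\bibitem{NP} R.~Nicoara, S.~Popa, {\it Connes--St{\o}rmer Bernoulli shifts of same
entropy are isomorphic}, arXiv:2612.17299.

\bibitem{O} D.S.~Ornstein, {\it Ergodic Theory, Randomness, and Dynamical
Systems}, Yale University Press, 1974.

\bibitem{Sh} P.C.~Shields, {\it Almost block independence}, Z. Wahrsch. Verw.
Gebiete {\bf49} (1979), 119--123.

\bibitem{V} D.~Voiculescu, {\it Dynamical approximation entropies and topological
entropy in operator algebras}, Commun. Math. Phys. {\bf170} (1995), 249--281.

\end{thebibliography}

\end{document}
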